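\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath, amssymb, hyperref}
\usepackage[centering, margin=1.02in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PG}{\mathrm{PG}}

\begin{document}

\title{Large arcs in projective planes of prime order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime. We prove that a set of more than $\frac67(p+1)$ points of $\PG(2,p)$, no three of them collinear, lies on a conic. This improves the constant $\frac{44}{45}$ of Voloch (1990), and the bound is sharp for $p=7,11,13$. It follows that long MDS codes over $\F_p$ are Reed--Solomon codes in a correspondingly wider range. The proof rests on a new identity for Segre's envelope of a large arc: along the envelope, its Hessian is the square of a polynomial.
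\end{abstract}

\maketitle

\section{Introduction}

An \emph{arc} in the projective plane $\PG(2,q)$ is a set of points with no three on a line. For odd $q$, an arc has at most $q+1$ points \cite{Bose}, and Segre \cite{Segre55} proved that the arcs of this size are exactly the conics. The problem of how large an arc must be in order to lie on a conic also goes back to Segre, and it governs the classification of long MDS codes.

The answer depends on the field. When $q$ is a large square, there are arcs of size $q-\sqrt q+1$ on no conic \cite{Kestenband}. When $q=p$ is prime, Voloch \cite{Voloch90} showed that every arc with more than
\begin{equation}\label{eq:voloch}
\tfrac{44}{45}\,p+\tfrac89
\end{equation}
points lies on a conic. To our knowledge, the constant $\frac{44}{45}$ has not been lowered since. Our main result replaces it by $\frac67$.

\begin{theorem}[Large arcs]\label{thm:main}
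Let $p$ be an odd prime. Every arc in $\PG(2,p)$ with more than $\frac67(p+1)$ points is contained in a conic.
\end{theorem}

For $p=7,11,13$ there are arcs of size $p-1$ on no conic (see \cite{BL,Hirschfeld}), and $p-1=\lfloor\frac67(p+1)\rfloor$ in each case. So Theorem \ref{thm:main} is sharp for these primes. We do not expect it to be sharp for large $p$. The largest examples we know of then come from cubic curves and have $p/2+O(\sqrt p)$ points \cite{Voloch87}. Whether the true constant is $\frac12$ remains open.

An arc in $\PG(r,p)$ is a set of points with no $r+1$ on a hyperplane. Theorem \ref{thm:main} extends to these by projection.

\begin{corollary}[Higher dimensions]\label{cor:mds}
Let $p$ be an odd prime, $r\ge2$ and $n\ge r+3$. If $n>\frac67(p+1)+r-2$, then every arc of size $n$ in $\PG(r,p)$ is contained in a normal rational curve.
\end{corollary}

Equivalently, for such $n$ and $r$, every linear MDS code over $\F_p$ of length $n$ and dimension $r+1$ is a (possibly extended) generalized Reed--Solomon code.

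\subsection{On Segre's envelope}

Let $\mathcal A\subset\PG(2,q)$ be an arc of size $k$. Through each of its points pass
\[
t:=q+2-k
\]
\emph{tangents}, that is, lines containing no other point of $\mathcal A$. For odd $q$, Segre \cite{Segre67} showed that the $kt$ tangents lie on a curve of degree $2t$ in the dual plane, called the envelope of $\mathcal A$. Applying the Hasse--Weil bound to its components, he deduced that $\mathcal A$ lies on a conic if $k>q-\frac14\sqrt q+\frac74$.

Voloch obtained \eqref{eq:voloch} by replacing Hasse--Weil with the St\"ohr--Voloch bound \cite{SV} for the linear system of conics. The same method underlies the work of Hirschfeld and Korchm\'aros \cite{HK} for prime powers. Ball and Lavrauw \cite{BL} argued instead in the original plane, by placing $\mathcal A$ on two curves of low degree. For primes this gives the threshold $p-\sqrt p+\frac72$, which beats \eqref{eq:voloch} for moderate $p$. The threshold in Theorem \ref{thm:main} is lower than both for every $p$. See \cite{BLsurvey} for a survey.

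\subsection{The Hessian of the envelope}

From now on $q=p$. Choose a vector in $\F_p^3$ representing each $a\in\mathcal A$, and let $x=(x_0,x_1,x_2)$ be coordinates on the dual plane. Put
\[
\ell_a(x):=a\cdot x,\qquad R:=\prod_{a\in\mathcal A}\ell_a,\qquad \theta:=\sum_{i=0}^2x_i^p\frac{\partial}{\partial x_i}.
\]
In \S\ref{sec:envelope} we construct a suitably normalized equation $F=0$ for the envelope. Write $H_F$ for the Hessian determinant of $F$, a form of degree $6t-6$.

\begin{theorem}[Hessian identity]\label{thm:hessian}
Suppose that $k\ge3$ and $t\ge2$. There is a form $U$ of degree $3t-3$ such that
\[
\theta(R^2F)=R^3U\qquad\text{and}\qquad H_F+2(2t-1)^2U^2\in(F,R).
\]
In particular, if $k>6t-6$, then $F$ divides $H_F+2(2t-1)^2U^2$.
\end{theorem}

The inequality $k>6t-6$ is equivalent to $k>\frac67(p+1)$. The proof of \eqref{eq:voloch} uses that the envelope has many rational points. Theorem \ref{thm:hessian} also uses that these points are cut out by the lines $\ell_a=0$, and that $F$ is known exactly along each of those lines.

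\subsection{Notation}

Let $K$ be an algebraic closure of $\F_p$. Forms and curves are taken over $K$, and \emph{rational} means defined over $\F_p$. We write $L_a$ for the line $\ell_a=0$, and call the points $L_a\cap L_b$ with $a\neq b$ \emph{nodes}. Since $\mathcal A$ is an arc, no three of these lines are concurrent. A \emph{form on $L_a$} is a homogeneous polynomial function on the subspace $\ell_a=0$ of $K^3$.

A \emph{frame} is a coordinate system $(X,Y,Z)$ obtained from $x$ by a matrix in $\mathrm{SL}_3(\F_p)$. The operator $\theta$ and the Hessian have the same expression in every frame. For a vector $x$ we put $x^p:=(x_0^p,x_1^p,x_2^p)$. Finally, $v$ denotes the order of a Laurent series in $s$, and a prime denotes $d/ds$.

\section{Sketch of the proof}

We outline the argument under the simplifying assumption that the envelope $C$ is a smooth curve.

The form $\theta F$ vanishes at the points of $C$ whose Frobenius image lies on the tangent line. It has a double zero along $C$ at each of the $kt$ points where a line $L_a$ touches $C$. These points account for all the zeros of $R$ on $C$. Hence $\theta F=RU$ on $C$, where $U$ has degree only
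\[
(2t+p-1)-k=3t-3.
\]

On $L_a$, the zeros of $\sqrt F$ and of $R/\ell_a$ together fill out the rational points. Thus $F$ determines $R/\ell_a$ along $L_a$, and we can compute $U$ to first order at each point of contact. We find that $U^2$ agrees to that order with a fixed multiple of $H_F$. Their difference is a form of degree $6t-6$ with $2kt$ zeros on a curve of degree $2t$. If $k>6t-6$, it therefore vanishes on $C$.

Now suppose that $C$ has a flex, at which the tangent line has contact $j\ge3$. There $H_F$ vanishes to order $j-2$, so $U$ vanishes too, and the Frobenius image lies on the tangent line. But this forces $U$ to vanish to order at least $j-1$, which is too much. So $C$ has no flexes and must be a conic.

In general the envelope may be reducible and singular, and singular curves can have no smooth flexes. In \S\ref{sec:branches} we use the identity to restrict the branches of a component and to bound its genus. In \S\ref{sec:conics} we combine this information with the St\"ohr--Voloch determinant for conics. We find that a reduced component of degree at least $3$ would force $k\le5t-9$.

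\section{Preliminary lemmas}

\begin{lemma}[Segre; see {\cite[Chapter 10]{Hirschfeld}}]\label{lem:segre}
For odd $p$, every arc in $\PG(2,p)$ with at least $p$ points is contained in a conic.
\end{lemma}

\begin{lemma}[Gluing]\label{lem:gluing}
For each $a\in\mathcal A$, let $h_a$ be a form of degree $e$ on $L_a$. Suppose that $h_a$ and $h_b$ agree on the subspace $\ell_a=\ell_b=0$ whenever $a\ne b$. Then some ternary form of degree $e$ restricts to $h_a$ on $L_a$ for every $a$.
\end{lemma}

\begin{proof}
Suppose that $h$ restricts correctly to $L_b$ for all $b$ in a subset $\mathcal B$, and let $a\notin\mathcal B$. On $L_a$, the form $h_a-h$ vanishes at the distinct nodes $L_a\cap L_b$ with $b\in\mathcal B$. It is therefore the restriction of $G\prod_{b\in\mathcal B}\ell_b$ for some form $G$, with $G=0$ if $|\mathcal B|>e$. Add this product to $h$ and continue by induction.
\end{proof}

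\begin{lemma}[Affine Hessian]\label{lem:affine}
Let $F$ be a ternary form of degree $n$, and let $f(y,z):=F(1,y,z)$. Then
\[
H_F(1,y,z)=n(n-1)f\,(f_{yy}f_{zz}-f_{yz}^2)-(n-1)^2B_f,
\]
where $B_f:=f_z^2f_{yy}-2f_yf_zf_{yz}+f_y^2f_{zz}$.
\end{lemma}

\begin{proof}
This is classical. In the Hessian matrix, add $y$ times the second row and $z$ times the third row to the first, and then do the same with the columns. By Euler's identity, the first row and column become $\big(n(n-1)f,\,(n-1)f_y,\,(n-1)f_z\big)$. Now expand the determinant.
\end{proof}

\section{The Hessian identity}\label{sec:envelope}

In this section $k\ge3$ and $t\ge2$. For $a\in\mathcal A$, choose a frame with $Z=\ell_a$ and put
\[
\Phi:=X^pY-XY^p.
\]
Two such frames differ on $L_a$ by an element of $\mathrm{SL}_2(\F_p)$, so the restriction of $\Phi$ to $L_a$ does not depend on the choice. It has a simple zero at each of the $p+1$ rational points of $L_a$. The restriction of $R/\ell_a$ has a simple zero at each of the $k-1$ nodes on $L_a$. Hence
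\begin{equation}\label{eq:T}
T_a:=\frac{\Phi}{R/\ell_a}\bigg|_{L_a}
\end{equation}
is a form of degree $t$ on $L_a$. Its zeros are simple, and they are the rational points of $L_a$ other than the nodes. These correspond to the tangents to $\mathcal A$ at $a$.

The next statement combines Segre's lemma of tangents with his construction of the envelope \cite{Segre67}; compare the scaled version in \cite{BL}. We give a proof because we need the normalization \eqref{eq:T}.

\begin{proposition}[The envelope]\label{prop:envelope}
There is a form $F$ of degree $2t$ whose restriction to $L_a$ is $T_a^2$ for every $a\in\mathcal A$. Any such $F$ has an irreducible factor of multiplicity one.
\end{proposition}

\begin{proof}
For $a\ne b$, choose a frame with $Y=\ell_b$ and $Z=\ell_a$. Write $R=YZG$, and let $w$ be the vector with coordinates $(1,0,0)$. Then \eqref{eq:T} gives $T_a(w)=1/G(w)$. Computing $T_b$ in the frame $(X,-Z,Y)$ gives $T_b(w)=-1/G(w)$. Thus
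\begin{equation}\label{eq:tangents}
T_a(w)=-T_b(w)\ne0,
\end{equation}
and Lemma \ref{lem:gluing} applies to the forms $T_a^2$.

As $T_a$ has simple zeros, no factor of $F$ has multiplicity greater than two. If none has multiplicity one, then $F$ is the square of a form, which restricts to $\epsilon_aT_a$ on $L_a$ for some signs $\epsilon_a$. By \eqref{eq:tangents} we have $\epsilon_a=-\epsilon_b$ for all $a\ne b$. This is impossible since $k\ge3$ and $p$ is odd.
\end{proof}

Fix such an $F$ for the rest of the paper.

\begin{proof}[Proof of Theorem \ref{thm:hessian}]
Take a frame with $Z=\ell_a$. By \eqref{eq:T}, there is a form $E$ of degree $2p+1$ with
\begin{equation}\label{eq:E}
(R/Z)^2F=\Phi^2+ZE.
\end{equation}
Since $\theta\Phi=0$ and $\theta Z=Z^p$, we have
\begin{equation}\label{eq:thetaE}
\theta(R^2F)=2Z^{p+1}\Phi^2+3Z^{p+2}E+Z^3\theta E.
\end{equation}
So $\ell_a^3$ divides $\theta(R^2F)$ for every $a$. Hence $U:=\theta(R^2F)/R^3$ is a form of degree $2t+p-1-k=3t-3$.

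Put $P:=H_F+2(2t-1)^2U^2$. We claim that $P|_{L_a}$ vanishes at least twice at each zero of $T_a$. Such a zero is rational, so we may choose the frame so that it is $(1,0,0)$. Parametrize $L_a$ by $(1,s,0)$, let $f(y,z)=F(1,y,z)$, and write
\[
T_a=\gamma_0s+\gamma_1s^2+O(s^3),\qquad f_z=f_0+f_1s+O(s^2),
\]
where $\gamma_0\ne0$. By \eqref{eq:T}, on $L_a$ we have
\begin{equation}\label{eq:rho}
(R/Z)^{-1}=\frac{T_a}{s-s^p}=\gamma_0+\gamma_1s+O(s^2).
\end{equation}

We first compute $U$. Let $E_0(s):=E(1,s,0)$. Differentiating \eqref{eq:E} in $Z$ at $(1,0,0)$, where $F$ vanishes, gives $E_0(0)=f_0/\gamma_0^2$. Since $\deg E\equiv1\pmod p$, Euler's identity shows that
\[
(\theta E)(1,s,0)=E_0+(s^p-s)E_0'=E_0(0)+O(s^2).
\]
By \eqref{eq:thetaE} we have $U=(R/Z)^{-3}\theta E$ on $L_a$. Therefore
\begin{equation}\label{eq:Ulocal}
U(1,s,0)=f_0(\gamma_0+3\gamma_1s)+O(s^2).
\end{equation}

Next we compute the Hessian. On $L_a$ we have $f=T_a^2$, so modulo $s^2$,
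\[
f\equiv0,\qquad f_y\equiv2\gamma_0^2s,\qquad f_{yy}\equiv2\gamma_0^2+12\gamma_0\gamma_1s.
\]
Also $f_{yz}=f_1+O(s)$. Hence, again modulo $s^2$,
\[
B_f\equiv(f_0^2+2f_0f_1s)(2\gamma_0^2+12\gamma_0\gamma_1s)-4\gamma_0^2f_0f_1s\equiv2f_0^2(\gamma_0^2+6\gamma_0\gamma_1s).
\]
By \eqref{eq:Ulocal}, this is $2U^2$ modulo $s^2$. The claim now follows from Lemma \ref{lem:affine}.

By the claim, $P/F$ restricts to a form of degree $4t-6$ on each $L_a$. These forms agree at the nodes, because $F$ does not vanish there. Lemma \ref{lem:gluing} gives a form $V$ such that $P-FV$ vanishes on every $L_a$, and so is a multiple of $R$. If $k>6t-6$, then $P-FV$ has smaller degree than $R$, and hence is zero.
\end{proof}

\section{Branches of the envelope}\label{sec:branches}

In this section and the next, we assume that
\begin{equation}\label{eq:range}
t\ge3\qquad\text{and}\qquad k\ge6t-5.
\end{equation}
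Then $p=k+t-2\ge7t-7>4t$. Let $C$ be an irreducible component of the envelope of multiplicity one, and let $d\le2t$ be its degree. It is not one of the $L_a$, and it contains no node. The sets $C\cap L_a$ are therefore disjoint, and they consist of rational points.

We have $d\ge2$. Indeed, $F|_{L_a}$ is a square, so if $C$ were a line then each of the $k$ points $C\cap L_a$ would also lie on the rest of the envelope. That curve has degree $2t-1<k$ and does not contain $C$.

Let $\widetilde C$ be the normalization of $C$, let $g$ be its genus, and put $\omega:=2g-2$. At a point of $\widetilde C$, choose a local parameter $s$ and represent the map to the plane by $x=x(s)\in K[[s]]^3$ with $x(0)\ne0$. We call this a \emph{branch}, with \emph{centre} $x(0)$. The vector $\nabla F(x)$ is orthogonal to $x$ and $x'$, and it is nonzero because $C$ has multiplicity one. So we may define
\[
D:=\det(x^p,x,x'),\qquad W:=\det(x,x',x''),\qquad \nabla F(x)=\kappa\,(x\times x'),
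\]
where $\kappa\in K((s))$ is nonzero. We write $R$ for $R(x(s))$, and similarly for other forms.

Say that an expression has \emph{weight} $(e,n)$ if replacing $x$ by $\lambda x$ and $s$ by $\tilde s$ multiplies it by $\lambda^e(ds/d\tilde s)^n$. The expressions $D,W,\kappa,R$ have weights $(p+2,1)$, $(3,3)$, $(2t-3,-1)$ and $(k,0)$. Each is thus a meromorphic section of a line bundle of degree $ed+n\omega$ on $\widetilde C$, and \eqref{eq:orders} below shows that $D$ and $W$ are nonzero. Summing over all branches gives
\begin{equation}\label{eq:degrees}
\begin{aligned}
\sum v(D)&=(p+2)d+\omega, &\qquad \sum v(W)&=3d+3\omega,\\
\sum v(\kappa)&=(2t-3)d-\omega, & \sum v(R)&=kd.
\end{aligned}
\end{equation}

After a change of coordinates in $\mathrm{SL}_3(K)$ and a rescaling of $x$, a given branch has the form
\[
x=(1,y,z),\qquad v(y)=i,\quad v(z)=j,\qquad 1\le i<j\le d.
\]
We call such coordinates \emph{adapted}. The vector $x^p$ is still formed in the original coordinates and then transformed, so $D$, $W$ and $\kappa$ are unaffected by the change of coordinates. In adapted coordinates,
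\begin{equation}\label{eq:cross}
x\times x'=(yz'-zy',\,-z',\,y'),\qquad W=y'z''-z'y'',\qquad x^p=\xi+O(s^p),
\end{equation}
where $\xi=(\xi_0,\xi_1,\xi_2)$ is a nonzero constant vector. Put
\[
\mu:=\begin{cases} j&\text{if }\xi_2\ne0,\\ i&\text{if }\xi_2=0\text{ and }\xi_1\ne0,\\ 0&\text{if }\xi_1=\xi_2=0.\end{cases}
\]
Then $\mu=0$ exactly when the centre is a rational point. Since $i+j\le4t<p$, the three entries of $x\times x'$ have orders $i+j-1$, $j-1$ and $i-1$, and
\begin{equation}\label{eq:orders}
v(D)=i+j-1-\mu,\qquad v(W)=i+j-3.
\end{equation}

\begin{lemma}[The identity on a branch]\label{lem:identity}
On every branch, $2D^2+\kappa WR^2=0$.
\end{lemma}

\begin{proof}
Since $F$ vanishes on $C$, the first identity of Theorem \ref{thm:hessian} gives
\[
RU=\theta F=x^p\cdot\nabla F=\kappa D.
\]
In adapted coordinates, with $f(y,z)=F(1,y,z)$, we have $f_y=-\kappa z'$ and $f_z=\kappa y'$. Differentiating $f(y(s),z(s))=0$ twice yields
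\[
f_{yy}y'^2+2f_{yz}y'z'+f_{zz}z'^2=-f_yy''-f_zz''=-\kappa W.
\]
Thus $B_f=-\kappa^3W$, and $H_F=(2t-1)^2\kappa^3W$ by Lemma \ref{lem:affine}. As $p\nmid2t-1$, Theorem \ref{thm:hessian} shows that $\kappa^3W+2U^2=0$. Multiply this by $R^2/\kappa^2$.
\end{proof}

\begin{lemma}[Types of branches]\label{lem:types}
Put $\delta:=v(\kappa)$ and $m:=v(R)$. Every branch satisfies $m\le2$ and $v(W)\le\delta$, and at least one of the following holds.
\begin{enumerate}
\item[(a)] $\delta=m=v(D)=v(W)=0$.
\item[(b)] The centre is rational, $v(D)=2$ and $v(W)=0$.
\item[(c)] $\delta\ge2+m/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $m>0$. Then the centre lies on exactly one $L_a$ and is rational, so $\mu=0$. Moreover $m=v(\ell_a)\in\{i,j\}$, and $m\le2$ because $F|_{L_a}$ has only double zeros. Hence $\mu+m\in\{0,i,j\}$ for every branch. Lemma \ref{lem:identity} and \eqref{eq:orders} give
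\begin{equation}\label{eq:delta}
\delta=i+j+1-2(\mu+m).
\end{equation}

We also need a lower bound for $\delta$. Since $p\nmid i$, we may choose the parameter so that $y=s^i$. The series $z(\zeta s)$ with $\zeta^i=1$ are distinct, because $\widetilde C\to C$ is birational. All of them are roots of the polynomial $f(s^i,u)\in K[[s]][u]$, so
\[
f(s^i,u)=h(s,u)\prod_{\zeta^i=1}\big(u-z(\zeta s)\big)\qquad\text{with } h\in K[[s]][u].
\]
Differentiating in $u$ and using $f_z=\kappa y'$, we obtain
\begin{equation}\label{eq:kappa}
is^{i-1}\kappa=h(s,z(s))\prod_{\zeta^i=1,\ \zeta\ne1}\big(z(s)-z(\zeta s)\big).
\end{equation}
In particular,
\begin{equation}\label{eq:conductor}
\delta\ge(i-1)(j-1).
\end{equation}

We now go through the three values of $\mu+m$. If $\mu+m=0$, then $\delta=v(W)+4$ and (c) holds.

If $\mu+m=j$, then $\delta=i+1-j\le0$, and \eqref{eq:conductor} forces $\delta=0$ and $(i,j)=(1,2)$. We are in case (a) if $\mu=2$, and in case (b) if $m=2$.

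If $\mu+m=i$, then $\delta=j-i+1\ge2$, and \eqref{eq:conductor} forces $i\le2$. Hence $v(W)=\delta+2i-4\le\delta$. Case (c) holds unless $\delta=2$ and $m=i$, that is, unless $(i,j,m)$ is $(1,2,1)$ or $(2,3,2)$. The first of these falls under (b).

It remains to exclude $(i,j,m)=(2,3,2)$, which we do by comparing leading coefficients. Take a frame in which $Z=\ell_a$ and the centre is $(1,0,0)$, and let $\gamma_0$ be as in \eqref{eq:rho}. For a suitable $\lambda\in K$, the coordinates $(X,Z,\lambda Z-Y)$ are adapted. In them we may take
\[
y=s^2,\qquad z=\beta s^3+O(s^4),\qquad \xi=(1,0,0),
\]
with $\beta\ne0$. From $f(0,u)=\gamma_0^2u^2+O(u^3)$ we get $h(0,0)=\gamma_0^2$. By \eqref{eq:cross}, \eqref{eq:kappa} and \eqref{eq:rho}, the leading terms of $D,W,\kappa,R$ are respectively
\[
\beta s^4,\qquad 6\beta s^2,\qquad \gamma_0^2\beta s^2,\qquad \gamma_0^{-1}s^2.
\]
Thus $2D^2+\kappa WR^2=8\beta^2s^8+O(s^9)$, which contradicts Lemma \ref{lem:identity}.
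\end{proof}

\begin{corollary}[Genus bound]\label{cor:genus}
We have $\omega\le\frac12(t-3)d$.
\end{corollary}

\begin{proof}
Sum $v(W)\le v(\kappa)$ over all branches. By \eqref{eq:degrees}, this gives $3d+3\omega\le(2t-3)d-\omega$.
\end{proof}

\section{Osculating conics}\label{sec:conics}

\begin{proposition}\label{prop:conic}
Under \eqref{eq:range}, every component $C$ of the envelope of multiplicity one is a conic.
\end{proposition}

\begin{proof}
Suppose that $d\ge3$. Let $\nu(x)$ be the vector of the six quadratic monomials in $x$, and write $\nu^{(n)}$ for the $n$-th derivative of $\nu(x(s))$. Following St\"ohr and Voloch \cite{SV}, consider
\[
S:=\det\big(\nu(x^p),\nu^{(0)},\nu^{(1)},\nu^{(2)},\nu^{(3)},\nu^{(4)}\big),
\]
which has weight $(2p+10,10)$.

We first check that $S\ne0$. The curve $C$ lies on no conic, so by B\'ezout's theorem every nonzero quadratic form has order at most $2d\le4t<p$ on a given branch. The quadratic forms therefore have a basis with distinct orders, all less than $p$. The leading coefficient of the Wronskian of this basis is a nonzero multiple of the Vandermonde determinant of the orders. So $\nu^{(0)},\dots,\nu^{(5)}$ are linearly independent over $K((s))$. If $S=0$, then $\nu(x^p)=\sum_{n\le N}c_n\nu^{(n)}$ for some $N\le4$ with $c_N\ne0$. The left side has derivative zero, so differentiating gives a linear relation in which $\nu^{(N+1)}$ has coefficient $c_N$. This is a contradiction.

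For each branch, put
\[
\varepsilon:=v(S)-2v(D)-2v(W).
\]
By \eqref{eq:degrees} and the weight of $S$,
\begin{equation}\label{eq:sumeps}
\sum\varepsilon=2\omega.
\end{equation}
We claim that every branch satisfies
\begin{equation}\label{eq:local}
\varepsilon\ge\tfrac12m-\delta,
\end{equation}
and we verify this in each case of Lemma \ref{lem:types}.

In case (a), the claim is that $v(S)\ge0$, which is clear.

In case (b) the centre is rational, so $\nu(x^p)$ is a constant multiple of $\nu(x(0))$ modulo $s^p$. By Taylor's formula,
\[
\nu(x(0))=\sum_{n=0}^4\frac{(-s)^n}{n!}\,\nu^{(n)}+O(s^5).
\]
Hence $v(S)\ge5$ and $\varepsilon\ge1$. This suffices, since $m\le2$ and $\delta\ge0$.

In case (c) we use adapted coordinates, which changes $S$ only by a nonzero constant. The six monomials in $x$ have orders $0,i,j,2i,i+j,2j$, whose sum is $4(i+j)$. By the definition of $\mu$, and since $p>j$, the coordinates of $x^p$ have orders at least $-\mu$, $i-\mu$ and $j-\mu$. So if a monomial in $x$ has order $w$, the corresponding entry of $\nu(x^p)$ has order at least $w-2\mu$. The corresponding entry of $\nu^{(n)}$ has order at least $w-n$. Expanding the determinant and using \eqref{eq:orders}, we get
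\[
v(S)\ge4(i+j)-2\mu-10=2v(D)+2v(W)-2.
\]
Thus $\varepsilon\ge-2\ge\frac12m-\delta$, which completes the proof of \eqref{eq:local}.

Summing \eqref{eq:local} over all branches, and using \eqref{eq:degrees} and \eqref{eq:sumeps}, gives
\[
2\omega\ge\tfrac12kd-(2t-3)d+\omega.
\]
By Corollary \ref{cor:genus}, it follows that $k\le(4t-6)+(t-3)=5t-9$. This contradicts \eqref{eq:range}.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $p+1=k+t-1$, the hypothesis says that $k\ge6t-5$. If $t\le2$, then $k\ge p$ and Lemma \ref{lem:segre} applies. So we may assume \eqref{eq:range}.

By Propositions \ref{prop:envelope} and \ref{prop:conic}, we have $F=QG$, where $Q$ is an irreducible quadratic form not dividing $G$. The conic $Q=0$ contains at least $k\ge5$ rational points, so it is defined over $\F_p$. If $L_a$ is not tangent to it, then $Q|_{L_a}$ has two simple zeros. Both are zeros of $G$, because $F|_{L_a}$ is a square. Distinct lines give distinct points, and $Q$ and $G$ have at most $2(2t-2)$ common zeros. So all but at most $2t-2$ of the lines $L_a$ are tangent to the conic. In other words, its dual conic $\mathcal C\subset\PG(2,p)$ satisfies
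\[
|\mathcal A\cap\mathcal C|\ge k-2t+2.
\]

Suppose that some $b\in\mathcal A$ is not on $\mathcal C$. The lines through $b$ split the $p+1$ points of $\mathcal C$ into pairs and at most two singletons, and $\mathcal A$ contains at most one point of each pair. Hence
\[
k-2t+2\le\frac{p+3}2=\frac{k+t+1}2,
\]
so $k\le5t-3$. This contradicts \eqref{eq:range}. Therefore $\mathcal A\subset\mathcal C$.
\end{proof}

The passage to higher dimensions is standard \cite{KM}. We include the short argument through Cauchy matrices, as in Roth and Lempel \cite{RL}.

\begin{proof}[Proof of Corollary \ref{cor:mds}]
Choose coordinates in which $r+1$ points of the arc are the unit vectors. The other $n-r-1\ge2$ points are the columns of a matrix $(M_{ij})$, all of whose square submatrices are nonsingular.

Keep any three rows of this matrix. The resulting columns, together with the three unit vectors, form a plane arc of size $n-r+2>\frac67(p+1)$. By Theorem \ref{thm:main} it lies on a conic, which must have an equation $\alpha YZ+\beta ZX+\gamma XY=0$. Dividing by $XYZ$, we see that the same three rows of $(1/M_{ij})$ are linearly dependent.

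So $(1/M_{ij})$ has rank at most two, and we may write $1/M_{ij}=\lambda_i(u_j)$ with vectors $u_j\in\F_p^2$ and linear forms $\lambda_0,\dots,\lambda_r$. No two $\lambda_i$ are proportional, since no two rows of $(M_{ij})$ are. The products $\prod_{h\ne i}\lambda_h$, for $0\le i\le r$, therefore form a basis of the binary forms of degree $r$, and they parametrize a normal rational curve. This curve passes through the $i$-th unit vector at the zero of $\lambda_i$, and through the $j$-th column at $u_j$.
\end{proof}

\end{document}
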